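# Stanley's conjecture fails for monomial ideals

Claude

*Autonomous unpublished manuscript*

**Abstract.** Stanley's inequality sdepth ≥ depth was disproved in 2016 for quotient rings S/I, with a gap of one. It has remained open for monomial ideals I. We disprove it for an ideal with a linear resolution of length two. We then show that no version survives up to a constant factor: for both I and S/I, the Stanley projective dimension can grow faster than (pdim)^{1+δ} for an absolute δ > 0. We also disprove Herzog's conjecture sdepth I ≥ sdepth S/I, Katthän's conjecture sdepth S/I ≥ depth S/I − 1, and Katthän's conjecture that the Betti poset determines the Stanley projective dimension.

## 1. Introduction

Let S = 𝕜[x₁,…,xₙ]. A *Stanley decomposition* of a multigraded S-module M writes it, as a multigraded vector space, as a finite direct sum of free modules mᵢ𝕜[Zᵢ], where each Zᵢ is a set of variables. The *Stanley depth* sdepth M is the largest possible value of minᵢ|Zᵢ|. The *Stanley projective dimension* is spdim M = n − sdepth M. Stanley [St] conjectured that sdepth M ≥ depth M, or equivalently that spdim M ≤ pdim M.

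The lcm-lattice of a monomial ideal determines its minimal free resolution [GPW]. Clark [C] constructed that resolution explicitly from the lattice for *lattice-linear* ideals, a class containing all monomial ideals with a linear resolution. Later work showed that the poset of Betti multidegrees, the *Betti poset*, already determines the resolution [CM, TV]. The lcm-lattice also determines spdim I and spdim S/I [IKM].

This raises the question of how far the minimal resolution controls the combinatorics of the monomials. Four conjectures express the expected answer, for every nonzero proper monomial ideal I.

1. sdepth I ≥ depth I (Stanley's conjecture for ideals).
2. sdepth S/I ≥ depth S/I − 1 (Katthän; see [K2] and [DGKM, §3.2]).
3. The Betti poset determines spdim I and spdim S/I (Katthän [K2]).
4. sdepth I ≥ sdepth S/I (Herzog [H, Conjecture 64]).

**Previous results.** Duval, Goeckner, Klivans and Martin [DGKM] found a ring S/I and a quotient of ideals I/J, each with depth 4 and Stanley depth 3. To my knowledge, no larger gap has been established and all four conjectures have remained open.

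Conjecture 1 holds for ideals with at most seven generators and for ideals with pdim I ≤ 1 [K1], and in at most five variables [P]. Conjecture 4 holds for squarefree ideals in few variables [KY]. Katthän [K2] proved that the part of Conjecture 3 about ideals implies Conjecture 1, and that the part about quotients implies Conjecture 2.

**New results.** All four conjectures are false. The following theorems hold over every field.

**Theorem A.**

1. *There is a squarefree monomial ideal I in 242 variables with a linear resolution, pdim I = 2 and spdim I ≥ 3. Thus sdepth I < depth I.*
2. *For every m ≥ 1 there is a squarefree monomial ideal I with a linear resolution, pdim I = 10m and spdim I ≥ 11m. There is also a Cohen–Macaulay Stanley–Reisner ring of depth 20m and Stanley depth at most 19m.*

So Stanley's inequality fails for lattice-linear ideals, and it fails at the smallest possible projective dimension. By Katthän's implications, **the Betti poset determines neither spdim I nor spdim S/I.**

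The next theorem shows that no additive or multiplicative constant repairs the inequality.

**Theorem B.** *There are constants 1 < D < Λ and squarefree monomial ideals I_t ⊂ S_t, for t ≥ 0, such that*

$$\operatorname{pdim}S_t/I_t\le 2D^t,\qquad \operatorname{spdim}I_t\ge \tfrac12\Lambda^t,\qquad \operatorname{spdim}S_t/I_t\ge \tfrac12\Lambda^t .$$

*In particular, for some δ > 0, the ratio spdim M/(pdim M)^{1+δ} is unbounded both on monomial ideals M = I and on quotients M = S/I.*

**Theorem C.** *For every r ≥ 1 there is a matroidal ideal I with sdepth S/I ≥ sdepth I + r.*

Theorems A and B start from a six-vertex example in [DGKM], to which the gluing theorem of that paper does not apply. For Theorem A we glue copies of it in a different way. For Theorem B we turn its obstruction into an inequality that is multiplicative under substitution of ideals. Theorem C is independent of this example. Section 7 gives a by-product on the length of characteristic-free resolutions.

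## 2. Preliminaries

Let V index the variables, and identify subsets of V with points of {0,1}^V. An interval [R,F] is a subcube, with *bottom* R and *top* F. Put

$$\operatorname{zer}[R,F]=|V\setminus F|,\qquad \operatorname{codim}[R,F]=|R|+|V\setminus F|.$$

These count the coordinates fixed to 0 and all fixed coordinates, respectively.

A family P ⊆ 2^V is *convex* if it contains [R,F] whenever it contains R and F. Let M(P) be the module with basis the monomials whose support lies in P. It is a quotient of two squarefree monomial ideals. If P is an up-set, then M(P) is an ideal. If P is a simplicial complex, then M(P) is its Stanley–Reisner ring 𝕜[P].

We use the following standard facts.

**(F1)** By Herzog, Vladoiu and Zheng [HVZ], sdepth M(P) is the maximum, over all partitions of P into intervals, of the smallest size of a top. Equivalently, spdim M(P) is the minimum, over these partitions, of the largest value of zer.

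**(F2)** If P′ is an up-set of P, there is an exact sequence

$$0\to M(P')\to M(P)\to M(P\setminus P')\to 0.$$

On disjoint sets of variables, M(P₁×P₂) = M(P₁) ⊗_𝕜 M(P₂).

**(F3)** The module M([R,F]) is resolved by a shifted Koszul complex. It has depth |F| and regularity |R|. A shelling of a complex filters its Stanley–Reisner ring by such modules, one for each facet F and its restriction face R.

**(F4)** For a simplicial complex X on V, let I(X) be the ideal generated by the monomials ∏_{i∉F} xᵢ with F ∈ X. Then pdim I(X) = reg 𝕜[X] [T]. Moreover, I(X) has a linear resolution if and only if X is Cohen–Macaulay [ER].

Let β(P) be the minimum, over interval partitions of P, of the largest size of a bottom. Taking complements in (F1) gives

$$\operatorname{spdim}I(X)=\beta(X),\qquad \operatorname{spdim}S/I(X)=\beta(2^V\setminus X).\tag{1}$$

Let sh(M) be the largest degree shift in the minimal free resolution of M, and write sh(P) = sh(M(P)). Our modules are generated in nonnegative degrees, so pdim M ≤ sh(M). By the long exact sequence of Tor, the value of sh on any term of a short exact sequence is at most the maximum of its values on the other two. Also, sh is additive on tensor products in disjoint variables, and sh([R,F]) = codim[R,F].

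The next lemma is a form of the pigeonhole argument in [DGKM].

**Lemma 1.** *Let U₁,…,U_s be pairwise disjoint up-sets of a complex X, with union U. Consider an interval partition of X in which fewer than s intervals have top in U and bottom outside U. Then some Uᵢ is a union of intervals of the partition. The hypothesis holds for every partition if |X∖U| < s.*

*Proof.* Choose i such that no interval has top in Uᵢ and bottom outside U. An interval meeting Uᵢ has its top in Uᵢ, so its bottom lies in some U_j. Its top then lies in U_j too. Hence j = i, and the interval is contained in Uᵢ. ∎

## 3. A family on six vertices

The family Q below is the relative complex Q′ of [DGKM, §3.1], with its vertices renamed. We prove everything we need about it.

On V₀ = {a,b,c,d,u,v}, define complexes A ⊂ B by the shellings

$$B=[\varnothing,uvbc]\sqcup[a,uvab]\sqcup[ac,uabc]\sqcup[d,uvcd]\sqcup[bd,vbcd],$$

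$$A=[\varnothing,abc]\sqcup[v,vab]\sqcup[d,bcd]\sqcup[u,ucd].$$

The family Q = B∖A has twenty members:

- five edges: ua, ub, uv, vc, vd;
- ten triangles: uab, uac, ubc, uva, uvb, uvc, uvd, vbc, vbd, vcd;
- the five tetrahedra of B.

A face of B lies in Q exactly when it contains one of these five edges.

**Lemma 2.** *We have depth M(Q) ≥ 4 and reg M(Q) ≤ 2. Each of the three families A, Q and 2^{V₀}∖B has sh ≤ 4.*

*Proof.* By the shellings, 𝕜[B] has depth 4, regularity at most 2 and sh ≤ 4. Likewise 𝕜[A] has depth 3, regularity at most 1 and sh ≤ 4. Now use the exact sequences

$$0\to M(Q)\to \Bbbk[B]\to \Bbbk[A]\to0,\qquad 0\to M(2^{V_0}\setminus B)\to S\to \Bbbk[B]\to 0. \qquad ∎$$

Call an interval of Q a *square* if it runs from an edge to a tetrahedron. Define ψ: Q → ℤ by

- ψ = 1 on uac, uva, uvd, vbd;
- ψ = −1 on ua, uv, vd;
- ψ = 0 elsewhere.

No tetrahedron of Q contains two of these four triangles. Every edge of Q contained in one of them is ua, uv or vd. Therefore

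$$\sum_{x\in Q}\psi(x)=1,\qquad \sum_{x\in C}\psi(x)\le0\quad\text{for every square }C.\tag{2}$$

**Lemma 3.** *In every interval partition of Q, some tetrahedron lies in an interval whose bottom has size at least 3. Also, some edge lies in an interval whose top has size at most 3.*

*Proof.* If either assertion fails, the partition contains five squares. They cover all twenty members of Q, contradicting (2). ∎

## 4. Proof of Theorem A

Fix N ≥ 2. For i,j,l ∈ {1,…,N}, let B_{ijl}, A_{ijl} and Q_{ijl} be the copies of B, A and Q on the vertices

$$u_{il},\quad v_{ij},\quad a_j,\quad b_j,\quad c_l,\quad d_l .$$

With these indices, each of the five edges of Q_{ijl} determines the triple (i,j,l). By contrast, each face of A_{ijl} involves at most two of the three indices.

Take two further vertices o and z. Let Γ₀ be the two-dimensional complex with the following facets. Listing them row by row, lexicographically within each row, gives a shelling.

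| Facet | Restriction face |
|---|---|
| o b_j c_l | contains b_j if j > 1, contains c_l if l > 1, and nothing else |
| a_j b_j c_l | a_j if l = 1, and a_j c_l otherwise |
| b_j c_l d_l | d_l if j = 1, and b_j d_l otherwise |
| v_{ij} a_j b_j | v_{ij} |
| u_{il} c_l d_l | u_{il} |

Let Γ be the cone over Γ₀ with apex z. It contains every A_{ijl}, is disjoint from every Q_{ijl}, and has O(N²) faces. By (F3), 𝕜[Γ] has depth 4 and regularity at most 2. Put

$$X_N=\Gamma\cup\bigcup_{i,j,l}B_{ijl}=\Gamma\sqcup\bigsqcup_{i,j,l}Q_{ijl}.$$

This is a three-dimensional complex on 2N²+4N+2 vertices. The N³ families Q_{ijl} are pairwise disjoint up-sets of it. Hence there is an exact sequence

$$0\to\bigoplus_{i,j,l}M(Q_{ijl})\to\Bbbk[X_N]\to\Bbbk[\Gamma]\to0 .$$

Adjoining variables that act as zero changes neither depth nor regularity. So Lemma 2 shows that 𝕜[X_N] is Cohen–Macaulay of dimension 4, with regularity at most 2. The regularity is exactly 2 because v_{ij}a_jc_l is a minimal nonface. By (F4), I(X_N) has a linear resolution and projective dimension 2.

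**Part 1.** Take N = 10, which gives 242 variables. Suppose X_N has an interval partition with all bottoms of size at most 2.

If an interval has its top in Q_{ijl} and its bottom in Γ, that bottom belongs to A_{ijl}. The union of all the A_{ijl} has 2N²+4N vertices and 7N²+2N edges. Counting the empty face too, the number of such intervals is at most

$$9N^2+6N+1=961<1000=N^3 .$$

By Lemma 1, the partition contains a partition of some Q_{ijl}. All its bottoms have size at most 2, contradicting Lemma 3. Thus spdim I(X_N) ≥ 3 by (1).

**Part 2.** Katthän [K2] suggested tensor products as a way to amplify the gap, but noted that Stanley depth is only superadditive. An averaging argument avoids this difficulty.

Let t = 5m, and let Y be the join of t copies of X_N. Then 𝕜[Y] is Cohen–Macaulay of dimension 20m and has regularity 10m. So I(Y) has a linear resolution and projective dimension 10m.

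The products of the families Q_{ijl} form N^{3t} disjoint up-sets of Y, each a copy of Q^t. For fixed t, only O(N^{3t−1}) faces lie outside them. By Lemma 1, for large N every interval partition of Y contains an interval partition of a copy of Q^t.

Intervals of Q^t are products of intervals of Q, so fixing all coordinates but one induces an interval partition of Q. Choose a uniformly random t-tuple of tetrahedra, and consider the interval containing it. By Lemma 3, in each coordinate its bottom has expected size at least (4·2+3)/5 = 11/5. Some bottom therefore has size at least 11t/5 = 11m, and spdim I(Y) ≥ 11m.

Similarly, for a uniformly random t-tuple of edges, the top has expected size at most (4·4+3)/5 = 19/5 in each coordinate. Thus sdepth 𝕜[Y] ≤ 19m. ∎

## 5. Proof of Theorem B

A nonconstant monotone function f: {0,1}^V → {0,1} defines a squarefree monomial ideal I_f = M(f⁻¹(1)), with S/I_f = M(f⁻¹(0)). Write sh(f) = sh(I_f). If g has m variables, let

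$$g\circ f=g\bigl(f(x^1),\dots,f(x^m)\bigr),$$

where x¹,…,x^m are disjoint blocks of variables.

We construct a function g for which substitution multiplies an upper bound on sh by D and a lower bound on spdim by Λ > D.

### 5.1. Shifts under substitution

The following construction is known in the theory of generalized mixed product ideals [HMY]; see also [Ay].

**Lemma 4.** *sh(g∘f) ≤ sh(g)·sh(f).*

*Proof.* Let 𝔽 be the minimal multigraded resolution of I_g. Its free summands have squarefree multidegrees T ⊆ {1,…,m} with |T| ≤ sh(g).

Let Jᵢ be the ideal generated by the copy of I_f in block i, and put J_T = ∏_{i∈T} Jᵢ. Replace each summand of 𝔽 of multidegree T by J_T. Replace each entry of the differential, which is a scalar times a monomial, by that scalar times the inclusion J_T ⊆ J_{T′}.

In the multidegree of a monomial w, the resulting complex is the strand of 𝔽 in multidegree {i : w ∈ Jᵢ}. It is therefore a resolution of I_{g∘f} by direct sums of the ideals J_T. Since sh(J_T) = |T|·sh(f), splitting it into short exact sequences proves the claim. ∎

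### 5.2. A multiplicative lower bound

A *fractional partition* of a cube is a system of weights w_C ≥ 0 on its subcubes such that Σ_C w_C **1**_C is identically 1. Given probability measures μ₀, μ₁ on the cube, define

$$\operatorname{Adv}(w)=\sum_C w_C\bigl(\mu_\varepsilon(C)-\mu_{1-\varepsilon}(C)\bigr)_+ ,$$

where x₊ = max(x,0). This does not depend on ε ∈ {0,1}, because Σ w_C μ_ε(C) = 1.

Let κ be either codim or zer. We say that f is *λ-hard for κ* if there are probability measures μ_ε supported on f⁻¹(ε) such that

$$\sum_C w_C\,\kappa(C)\,\mu_\varepsilon(C)\ \ge\ \lambda\operatorname{Adv}(w)\tag{3}$$

for every fractional partition w and both values of ε. This definition and the next proof adapt ideas from query complexity: composition of conical juntas [GJ], and measuring cost per unit of bias [BBGM].

**Lemma 5.** *If g is λ-hard for codim and f is λ′-hard for zer, then g∘f is λλ′-hard for zer.*

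*Proof.* Let μ_ε and μ′_ε be the measures for g and f. Define ν_ε by sampling y from μ_ε and then sampling the blocks xⁱ independently from μ′_{yᵢ}. It is supported on (g∘f)⁻¹(ε).

Let w be a fractional partition of the large cube. For C = C₁×⋯×C_m and s ∈ {0,1}, put

$$p_i^C(s)=\mu'_s(C_i),\qquad e_i^C(s)=\bigl(p_i^C(s)-p_i^C(1-s)\bigr)_+ .$$

Then

$$p_i^C(y_i)=\min\{p_i^C(0),p_i^C(1)\}+e_i^C(0)\,\mathbf 1_{y_i=0}+e_i^C(1)\,\mathbf 1_{y_i=1}.$$

Multiplying out gives ∏ᵢ pᵢ^C(yᵢ) = Σ_E v_{C,E} **1**_E(y), where E runs over the subcubes of {0,1}^m and v_{C,E} ≥ 0. For every y we have Σ_C w_C ∏ᵢ pᵢ^C(yᵢ) = 1. So the weights w̄_E = Σ_C w_C v_{C,E} form a fractional partition. Moreover ν_ε(C) = Σ_E v_{C,E} μ_ε(E), and therefore Adv(w) ≤ Adv(w̄).

Fix y and i. Give Cᵢ the weight w_C ∏_{j≠i} p_j^C(y_j), adding the weights when the same Cᵢ recurs. This is a fractional partition of the cube of block i. Applying (3) for f with ε = yᵢ gives

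$$\sum_C w_C\operatorname{zer}(C_i)\prod_j p_j^C(y_j)\ \ge\ \lambda'\sum_C w_C\,e_i^C(y_i)\prod_{j\ne i}p_j^C(y_j)\ =\ \lambda'\sum_{\substack{E\ni y\\ E\text{ fixes }i}}\bar w_E .$$

Sum over i, average over y with respect to μ_ε, and apply (3) for g:

$$\sum_C w_C\operatorname{zer}(C)\,\nu_\varepsilon(C)\ \ge\ \lambda'\sum_E\bar w_E\operatorname{codim}(E)\,\mu_\varepsilon(E)\ \ge\ \lambda\lambda'\operatorname{Adv}(w).\qquad ∎$$

**Lemma 6.**

1. *If f is λ-hard for zer, then spdim I_f ≥ λ and spdim S/I_f ≥ λ.*
2. *The function f₀ = x₁ ∨ x₂ is ½-hard for zer, and sh(f₀) = 2.*

*Proof.* (1) Extend an interval partition of f⁻¹(ε) by singletons to a partition of the whole cube, and give each part weight 1. Since f is constant on each part, Adv = 1. The left side of (3) is an average of zer over the original intervals. Now use (F1).

(2) Let μ₀ be concentrated at 00, and let μ₁ be uniform on {01,10}. Writing ∗ for a free coordinate,

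$$\operatorname{Adv}(w)=\tfrac12(w_{0*}+w_{*0})+w_{00}.$$

For ε = 0, the left side of (3) equals 2 Adv(w). For ε = 1 it equals

$$\tfrac12(w_{0*}+w_{*0}+w_{01}+w_{10}).$$

The coefficient of x₁x₂ in the identity Σ w_C **1**_C = 1 gives w₀₁+w₁₀ = w₀₀+w₁₁ ≥ w₀₀. This proves (3) with λ = ½. Finally, I_{f₀} = (x₁,x₂) has sh = 2. ∎

### 5.3. A threshold function

Define φ on {0,1}^{V₀} by φ = 0 on A, φ = 1 on Q, and φ = 2 outside B. This function is monotone. We show that subcubes of codimension slightly above 4k can hardly distinguish two consecutive values of a sum of k copies of φ.

Put η = 1/1000. Given measures μ₀ and μ₁, call a subcube C *balanced* if μ_{1−ε}(C) ≥ (1−η)μ_ε(C) for both values of ε. All implied constants below are absolute.

**Lemma 7.** *For all large k there are a monotone function h of 6k variables with sh(h) ≤ 4k, and probability measures μ_ε on h⁻¹(ε), with the following property. For every fractional partition w,*

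$$\sum_{\substack{C\text{ unbalanced}\\ \operatorname{codim}C<4.05k}}w_C\bigl(\mu_0(C)+\mu_1(C)\bigr)\le e^{-\Omega(k)} .$$

*Proof.* Let π be the measure on {0,1}^{V₀} that spreads mass 0.999 uniformly over Q and mass 0.001 uniformly over its complement. Let ρ > 0 be its smallest point mass. On k blocks put

$$\Pi=\pi^{\otimes k},\qquad \Phi=\sum_{i=1}^k\varphi(x^i).$$

For a subcube C = C₁×⋯×C_k, let p_C(j) = Π(Φ = j | C). Conditioned on C, the blocks are still independent. Call block i *mixed* if Cᵢ meets both Q and its complement. Call C *smooth* if it has at least k/1000 mixed blocks.

*Step 1: an estimate for smooth subcubes.* Put ξ = η/4. We claim that, uniformly over smooth C and integers j,

$$(1-\xi)\,p_C(j)\le p_C(j\pm1)+e^{-\Omega(k)}.\tag{4}$$

In a mixed block, φ takes two consecutive values with probability at least ρ each. Its law is thus a mixture in which the uniform law on two consecutive integers has weight 2ρ. Consequently p_C is a mixture of translates of binomial laws Bin(n,½). By Hoeffding's inequality, the components with n < ρk/1000 have total weight e^{−Ω(k)}.

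It remains to check (4) for bₙ(j) = 2⁻ⁿ·(n choose j) with n ≥ ρk/1000. If |j − n/2| ≤ ξn/8 and n is large, then bₙ(j±1) ≥ (1−ξ)bₙ(j). Otherwise bₙ(j) ≤ e^{−Ω(n)}. This proves (4).

*Step 2: the function and the measures.* The whole cube is smooth; write p for the law of Φ on it. Choose θ maximizing p. For large k, (4) gives

$$p(\theta)\ge\frac1{2k+1},\qquad (1-2\xi)\,p(\theta)\le p(\theta+1)\le p(\theta).\tag{5}$$

Let h = 1 exactly when Φ > θ. Let μ_ε be Π conditioned on Φ = θ+ε. Then

$$\mu_\varepsilon(C)=\Pi(C)\,\frac{p_C(\theta+\varepsilon)}{p(\theta+\varepsilon)}.\tag{6}$$

Filter I_h by the vector (φ(x¹),…,φ(x^k)), using a linear extension of the product order. Each quotient is a tensor product of k of the three modules in Lemma 2. Hence sh(h) ≤ 4k.

*Step 3: smooth unbalanced subcubes.* Suppose C is smooth and μ_{1−ε}(C) < (1−η)μ_ε(C). By (5) and (6),

$$p_C(\theta+1-\varepsilon)\le\frac{1-4\xi}{1-2\xi}\,p_C(\theta+\varepsilon)\le(1-2\xi)\,p_C(\theta+\varepsilon).$$

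Together with (4), this gives ξ·p_C(θ+ε) ≤ e^{−Ω(k)}. Using (5) and (6) again,

$$\mu_0(C)+\mu_1(C)\le2\mu_\varepsilon(C)\le e^{-\Omega(k)}\,\Pi(C).$$

Since Σ w_C Π(C) = 1, these subcubes contribute at most e^{−Ω(k)}.

*Step 4: the remaining subcubes.* Define χ = 4+2ψ on Q and χ = 0 elsewhere, so that 0 ≤ χ ≤ 6. We claim that

$$\mathbb E_\pi[\chi\mid C_i]\le\operatorname{codim}C_i\quad\text{whenever block }i\text{ is not mixed}.$$

This is clear if Cᵢ is disjoint from Q. If Cᵢ ⊆ Q, there are three cases.

- A square has codimension 4, and the average of χ on it is at most 4 by (2).
- A two-element interval has codimension 5. It contains only one triangle, so the average is at most 5.
- A singleton has codimension 6.

Let Y = Σᵢ χ(xⁱ). Let 𝒞 be the set of subcubes that are not smooth and have codimension less than 4.05k. For C ∈ 𝒞,

$$\mathbb E_\Pi[Y\mid C]\le\operatorname{codim}C+6k/1000<4.056k.$$

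By Chebyshev's inequality, Π(Y ≤ 4.07k | C) ≥ ½ for large k.

On the other hand, (2) shows that χ has average 4.1 on Q. So E_Π Y = 0.999·4.1k > 4.09k. Hoeffding's inequality now gives

$$\tfrac12\sum_{C\in\mathcal C}w_C\,\Pi(C)\le\Pi(Y\le4.07k)\le e^{-\Omega(k)}.$$

By (5) and (6), μ_ε(C) ≤ O(k)·Π(C). Thus 𝒞 also contributes at most e^{−Ω(k)}. ∎

### 5.4. Removing the error terms

Lemma 5 requires an inequality with no additive error. We obtain one by adding a small selector, which makes the two measures agree exactly on subcubes of small codimension.

**Lemma 8.** *For every sufficiently large multiple k of 100, there is a monotone function g with sh(g) ≤ 4.02k that is 4.04k-hard for codim.*

*Proof.* Let K = k/100, and take h, μ₀, μ₁ from Lemma 7. The input of g is a triple (s,x,x′), where s is a list of K pairs of bits and x, x′ are inputs of h.

- If some pair of s is 00 or 11, the first such pair determines g: the value is 0 for 00 and 1 for 11.
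- Otherwise, let r(s) be the parity of the number of pairs equal to 10. Put g = h(x) if r(s) = 0, and g = h(x′) if r(s) = 1.

The function g is monotone in x and x′. Raising a bit of s can affect g only by removing a decisive pair 00 or by creating a decisive pair 11. So g is monotone.

Filter I_g by the value of s. Each nonzero quotient is the module of a single point of {0,1}^{2K}, tensored with a free module or with a copy of I_h extended by free variables. Hence sh(g) ≤ 2K+4k = 4.02k.

Define ν_ε as follows. Choose s uniformly from {01,10}^K. Then choose (x,x′) from μ_ε⊗μ_{1−ε} if r(s) = 0, and from μ_{1−ε}⊗μ_ε if r(s) = 1. This measure is supported on g⁻¹(ε).

Fix ε and a fractional partition w, and put

$$L=\sum_C w_C\operatorname{codim}(C)\,\nu_\varepsilon(C).$$

The whole cube contributes to neither L nor Adv(w). If its weight is 1 there is nothing to prove. Otherwise we delete it and rescale the other weights. We may therefore assume **L ≥ 1**.

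Put λ = 4.05k, and write C = Z×C′×C″ according to the three parts of the input. The inequality

$$\lambda\bigl(\nu_\varepsilon(C)-\nu_{1-\varepsilon}(C)\bigr)_+\le\operatorname{codim}(C)\,\nu_\varepsilon(C)$$

holds in each of the following cases.

1. *codim C ≥ λ.* This is immediate.
2. *codim Z < K.* Some pair of s is completely free. Both parities then have the same mass in Z, so ν₀(C) = ν₁(C).
3. *codim Z ≥ K, and C′ and C″ are balanced.* Then ν_{1−ε}(C) ≥ (1−η)²ν_ε(C), and 2ηλ ≤ K.

For every remaining C, one of C′ and C″ is unbalanced and has codimension less than λ. Fixing (s,x′) induces a fractional partition of the x-cube, and fixing (s,x) induces one of the x′-cube. Applying Lemma 7 to these and averaging, we find that the remaining subcubes have Σ w_C ν_ε(C) ≤ e^{−Ω(k)}. Therefore

$$\lambda\operatorname{Adv}(w)\le L+\lambda e^{-\Omega(k)}\le\bigl(1+\lambda e^{-\Omega(k)}\bigr)L .$$

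For large k this gives L ≥ 4.04k·Adv(w). ∎

### 5.5. Conclusion

Fix k and g as in Lemma 8. Put D = 4.02k and Λ = 4.04k. Starting from f₀ = x₁∨x₂, define f_t = g∘f_{t−1} and I_t = I_{f_t}.

By Lemma 4, pdim S_t/I_t ≤ sh(I_t) ≤ 2D^t. By Lemmas 5 and 6(2), f_t is ½Λ^t-hard for zer. Lemma 6(1) gives both lower bounds of Theorem B. Its last assertion holds for any δ > 0 with D^{1+δ} < Λ. ∎

## 6. Proof of Theorem C

Let T be a set of size n = 2r+4. Let G be an index set consisting of a symbol 0 and a symbol g_E for each nonempty E ⊆ T. Put q = n+|G| and M = q|G|.

For each g ∈ G, let W_g be a disjoint union of q *blocks*, each of size N. On V = T ⊔ ⨆_g W_g define

$$X=\{F\subseteq V:\ T\not\subseteq F,\text{ and }F\text{ meets each of the }M\text{ blocks in at most one element}\}.$$

This is the independence complex of a partition matroid. So I = I(X) is generated by the bases of the dual matroid and is matroidal. By (1), it suffices to prove that, for large N,

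$$\beta(X)\ge M+r+2,\qquad \beta(2^V\setminus X)\le M+2 .$$

**The lower bound.** For each choice of one element from every block, the faces containing those M elements form an up-set of X. These N^M up-sets are disjoint, and only O(N^{M−1}) faces lie outside them. By Lemma 1, for large N every interval partition of X contains a partition of one of them.

Deleting the M common elements gives an interval partition of the proper subsets of T. Let R_s be the bottom of the interval with top T∖{s}. For s ≠ s′, the set T∖{s,s′} cannot lie in both of the corresponding intervals. So s′ ∈ R_s or s ∈ R_{s′}. Hence Σ|R_s| ≥ n(n−1)/2, and some |R_s| is at least ⌈(n−1)/2⌉ = r+2. This proves the lower bound.

**The upper bound.** Call a subset of W_g *overfull* if it meets some block in at least two elements. The subsets that are not overfull can be partitioned into singletons, whose bottoms have size at most q.

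The overfull subsets can be partitioned into intervals with bottoms of size at most q+1. To do so, order the blocks and their elements. Then specify the first block met at least twice, the first two chosen elements in it, and the exact intersection with all earlier blocks.

For F ⊆ V put

$$\sigma(F)=T\setminus F,\qquad e(F)=\{g\in G: F\cap W_g\text{ is overfull}\}.$$

Then F ∉ X exactly when σ(F) = ∅ or e(F) ≠ ∅. The sets with σ(F) = ∅ form one interval, whose bottom has size n ≤ M. We cover the other nonfaces by families of two kinds.

*First kind.* For ∅ ≠ E ⊆ T, put p_E = {g_E} if |E| is odd, and p_E = {g_E,0} if |E| is even. Also put p_∅ = ∅. The families

$$\{F:\ \sigma(F)\supseteq E,\ e(F)=p_E\},\qquad \varnothing\ne E\subseteq T,$$

are disjoint and consist of nonfaces. Each is the product of the interval [∅,T∖E] with, for every g, either the overfull or the non-overfull subsets of W_g. It therefore has an interval partition with bottoms of size at most M+|p_E| ≤ M+2.

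*Second kind.* Fix σ ≠ ∅ and an edge {e, e∪{g}} of the cube 2^G. In the family

$$\{F:\ \sigma(F)=\sigma,\ e(F)\in\{e,\,e\cup\{g\}\}\},$$

all coordinates in W_g are free. So it has an interval partition with bottoms of size at most n+(|G|−1)(q+1) ≤ M.

For fixed σ ≠ ∅, the nonfaces not covered by the first kind are exactly those with e(F) in

$$H_\sigma=2^G\setminus\{p_E:E\subseteq\sigma\}.$$

It remains to find a perfect matching of H_σ by edges of the cube.

Start with the matching of 2^G in direction 0. Deleting the vertices p_E leaves their partners p_E△{0} unmatched. Fix s ∈ σ, and pair the subsets of σ by adding or removing s. Consider a pair (E,E′) with |E| odd and |E′| even.

- If E′ = ∅, the unmatched vertices {g_E,0} and {0} are adjacent. Match them.
- Otherwise the unmatched vertices are {g_E,0} and {g_{E′}}. Remove the matching edge between {g_E,g_{E′}} and {g_E,g_{E′},0}. Match {g_E,0} to {g_E,g_{E′},0}, and match {g_{E′}} to {g_E,g_{E′}}.

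Different pairs use disjoint vertices, so the result is a perfect matching of H_σ. Its edges give families of the second kind that complete the partition. ∎

## 7. A by-product on characteristic-free resolutions

Clark [C] observes that lattice-linearity depends on the characteristic. His example is the Stanley–Reisner ideal of the six-vertex projective plane. Substituting this ideal into itself shows that no characteristic-free construction of resolutions has length within a constant factor of the minimum.

**Proposition 9.** *There are squarefree monomial ideals J_t with pdim J_t ≤ 5^t in every characteristic other than 2, and pdim J_t ≥ 3(6^t−1)/5 in characteristic 2.*

*Proof.* Write the ideal of the projective plane as I_g. By Hochster's formula, Tor_*(I_g,𝕜) vanishes in multidegree (1,…,1) if char 𝕜 ≠ 2. If char 𝕜 = 2, then Tor₃ is nonzero in that multidegree.

Let J_t be the ideal of the t-fold iterate of g, with J₀ = (x). Outside characteristic 2 we have sh(g) ≤ 5, and Lemma 4 gives the upper bound.

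In characteristic 2, use the resolution from the proof of Lemma 4. Its summands indexed by T ≠ {1,…,6} form a subcomplex and have no Tor in the full multidegree. By minimality, the quotient complex has zero differential. The Künneth formula now shows that a nonzero Torᵢ(J_{t−1},𝕜) in the full multidegree gives a nonzero Tor_{3+6i}(J_t,𝕜) in the full multidegree. Induction from i = 0 gives the lower bound. ∎

**What remains open.** The exponent δ obtained in Theorem B is very small, and I have not determined the best one. I also do not know whether spdim I is bounded by any function of pdim I, even when pdim I = 2.
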